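\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\newcommand{\loc}{\textnormal{loc}}
\newcommand{\e}{\varepsilon}
\newcommand{\te}{\tilde\varepsilon}
\newcommand{\lsl}{\frac{\lambda_s}{\lambda}}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Blowup by soliton collision for critical gKdV]{Finite time blowup by soliton collision for the mass critical generalized KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
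We describe the collision of two solitons with very different speeds for the equation
$\partial_tu+\partial_x(\partial_x^2u+u^5)=0$. Let $Q$ be the ground state, let $\delta>0$ be small, and let $u$ be any solution which is asymptotic in $H^1$, as $t\to-\infty$, to
\[
Q(x-t)-\delta^{\frac12}Q\big(\delta(x-\delta^2t)\big).
\]
We prove that $u$ blows up at a finite time $T$ and at a finite point, with
\[
\|\partial_xu(t)\|_{L^2}\sim\|Q'\|_{L^2}\big(5a_*\delta\,(T-t)\big)^{-\frac25},\qquad a_*=1+O(\delta^{\frac15}).
\]
The singularity is produced by the tail of the slow soliton, before the two centers meet. We compute its time and location, and we show that it persists under small perturbations in $H^1$. If the two solitons have the same sign, the fast one is instead flattened, by a factor which is arbitrarily large for small $\delta$.

These results contrast with the subcritical case, where both solitons survive such a collision almost unchanged.
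\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation and main result}
This article is about collisions of solitons for the mass critical generalized Korteweg--de Vries equation
\begin{equation}\label{gkdv}
\partial_tu+\partial_x\big(\partial_x^2u+u^5\big)=0,\qquad u(t,x)\in\R,\quad x\in\R .
\end{equation}
The flow preserves the mass and the energy
\[
M(u)=\int u^2,\qquad E(u)=\frac12\int(\partial_xu)^2-\frac16\int u^6 .
\]
Its symmetries include translations, the change of sign, and the scaling $\lambda^{1/2}u(\lambda^3t,\lambda x)$, which does not change the mass. By \cite{KPV}, the Cauchy problem is locally well-posed in $H^1(\R)$ and higher regularity persists. If the maximal time of existence $T$ is finite, then $\|\partial_xu(t)\|_{L^2}\to\infty$ as $t\uparrow T$.

The ground state $Q(x)=(3\sech^2(2x))^{1/4}$ solves $Q''+Q^5=Q$. Set
\[
Q_{\lambda,\sigma}(x)=\lambda^{-\frac12}Q\Big(\frac{x-\sigma}{\lambda}\Big).
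\]
The solitons of \eqref{gkdv} are the solutions $\pm Q_{\lambda,\sigma+t/\lambda^2}$. They all have the same mass and zero energy. Using the symmetries, any two solitons with different speeds can be written
\begin{equation}\label{R12}
R_1(t,x)=Q(x-t),\qquad R_2(t,x)=\iota\,\delta^{\frac12}Q\big(\delta(x-\delta^2t)\big),\qquad 0<\delta<1,\quad\iota=\pm1 .
\end{equation}
Put $R=R_1+R_2$. A \emph{pure two-soliton} is an $H^1$ solution, defined for $t$ near $-\infty$, such that
\begin{equation}\label{pure}
\lim_{t\to-\infty}\|u(t)-R(t)\|_{H^1}=0 .
\end{equation}
Martel \cite{Ma05} proved existence and uniqueness of such a solution for positive solitons. Existence holds for both signs (see Remark~\ref{rk:exist}), and we shall not use uniqueness. The \emph{collision problem} is to determine what happens to $u$ when the fast soliton catches up with the slow one.

Let us review what is known when $u^5$ is replaced by a subcritical nonlinearity.
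\begin{itemize}
\item For the integrable powers $u^2$ and $u^3$, explicit formulas show that collisions are elastic.
\item For the power $u^4$ and very different speeds, Martel and Merle \cite{MM11a} proved that both solitons survive with nearly the same sizes, and that a small nonzero residue is created. See \cite{MM09,Mu} for more general nonlinearities.
\item For nearly equal speeds, the collision is again almost elastic but not elastic \cite{MM11b}.
\end{itemize}
These works rely on the stability of the solitons, which fails for \eqref{gkdv}. For other critical models, inelasticity of two-soliton interactions was proved in \cite{MM18,JL}, and solutions of the mass critical Schr\"odinger equation in which several concentrating bubbles meet were built in \cite{MR}.

For \eqref{gkdv}, the following results are related to our subject.
\begin{itemize}
\item Near one soliton, blowup was proved in \cite{Me,MM02}. For data with a small weighted norm on the right, the only blow-up rate near the solitons is $(T-t)^{-1}$, and the bubble escapes to infinity \cite{MMR1}.
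\item A slowly decaying tail placed ahead of a soliton changes its scale. A negative tail produces exotic blowup at infinity \cite{MMR3,Man}, and a positive tail produces flattening \cite{MP20}.
\item Blowup at a finite point was found by Martel and Pilod, with the rate $(T-t)^{-2/5}$ in \cite{MP24} and the rates $(T-t)^{-\nu}$, $\frac37<\nu<\frac12$, in \cite{MP26}. These solutions are constructed backwards from the blow-up time.
\item Special solutions with several bubbles were constructed in \cite{CM,LY1,LY2}. Their bubbles separate from each other in the regime which is described.
\end{itemize}
To our knowledge, the outcome of a collision was not known for \eqref{gkdv}, for any choice of speeds and signs. We determine it for opposite signs and very different speeds. Define
\begin{equation}\label{xdelta}
m_0=\frac14\int Q,\qquad x_\delta=\frac1\delta\log\Big(2m_0\,12^{-\frac14}\,\delta^{\frac12}\Big)=-\frac{|\log\delta|}{2\delta}+O\Big(\frac1\delta\Big).
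\end{equation}

\begin{theorem}[Opposite signs]\label{th:1}
Let $\iota=-1$ and let $\delta>0$ be small enough. Then every solution $u$ of \eqref{gkdv} satisfying \eqref{pure} blows up at a finite time $T$. For $t$ close to $T$,
\begin{equation}\label{dec}
u(t)=Q_{\lambda(t),\sigma(t)}+R_2(t)+\eta(t),\qquad \|\eta\|_{L^2}\lesssim\delta^{\frac12},\qquad \lambda\|\partial_x\eta\|_{L^2}\lesssim\delta^{\frac12}\lambda^{\frac14},
\end{equation}
and there exist $a_*>0$ and $x_*\in\R$ such that
\begin{equation}\label{rate}
\lambda(t)\sim\big(5a_*\delta\,(T-t)\big)^{\frac25},\qquad x_*-\sigma(t)\sim\frac{\lambda^{\frac12}(t)}{a_*\delta}\qquad\text{as }t\uparrow T .
\end{equation}
In particular, $\|\partial_xu(t)\|_{L^2}\sim\|Q'\|_{L^2}\lambda^{-1}(t)$. Moreover,
\begin{equation}\label{const}
a_*=1+O(\delta^{\frac15}),\qquad x_*=x_\delta+O(\delta^{-\frac45}),\qquad T=x_\delta-\frac{25}{12\,\delta}+O(\delta^{-\frac45}).
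\end{equation}
\end{theorem}

The slow soliton has width $1/\delta$, and at time $T$ it is centered near the origin. By \eqref{const}, the singularity appears about $\frac12|\log\delta|$ widths to its left. So the fast soliton never reaches the core of the slow one.

For equal signs, the same interaction acts in the opposite direction.

\begin{theorem}[Equal signs]\label{th:2}
Let $\iota=1$ and $\bar\lambda>1$. There exists $C>0$ such that, for $\delta$ small enough depending on $\bar\lambda$, every solution $u$ of \eqref{gkdv} satisfying \eqref{pure} exists up to a time $\bar t$ at which, for some $\bar\sigma\in\R$,
\[
\|u(\bar t)-Q_{\bar\lambda,\bar\sigma}-R_2(\bar t)\|_{H^1}\le C\delta^{\frac12}.
\]
\end{theorem}

\begin{remark}
Both statements follow from Theorem~\ref{th:3}, which applies to a whole ball of $H^1$ and requires no decay in space. Hence the blowup in Theorem~\ref{th:1} is stable. The proof also shows that the explicit data
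\[
u_0(x)=Q(x)-\delta^{\frac12}Q\big(\delta(x-D)\big),\qquad D\ge K\delta^{-1}|\log\delta|,
\]
lead to the same type of blowup, where $K$ is an absolute constant.
\end{remark}

\begin{remark}
Two questions are left open. We do not treat solitons with comparable speeds. For equal signs, we do not determine the behavior of $u$ for large time. Formally, the flattening goes on until the two solitons have comparable widths, and then no small parameter remains.
\end{remark}

\subsection*{Notation}
We write $(\cdot,\cdot)$ for the scalar product of $L^2(\R)$, and
\[
\Lambda g=\tfrac12g+yg',\qquad \cL g=-g''+g-5Q^4g .
\]
The space $\cY$ consists of the smooth functions all of whose derivatives are $O((1+|y|)^Ne^{-|y|})$, with $N$ depending on the derivative. For a constant $B\ge400$, fixed in Section~\ref{S:4}, let
\[
\|g\|_{\loc}^2=\int g^2e^{-\frac{|y|}2},\qquad \|g\|_{H^k_B}^2=\sum_{j\le k}\int(\partial_y^jg)^2e^{\frac yB},\qquad L^2_B=H^0_B,
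\]
\[
\Pi(g)=|(g,Q)|+|(g,\Lambda Q)|+|(g,y\Lambda Q)| .
\]
The weight $\Phi(y)=(1+e^{-y/2})^{-1}$ satisfies
\[
\Phi'=\tfrac12\Phi(1-\Phi),\qquad |\Phi''|\le\tfrac12\Phi',\qquad|\Phi'''|\le\tfrac14\Phi' .
\]
Constants in $\lesssim$ and $O(\cdot)$ never depend on $\delta$ or on time.

Differential inequalities are derived for smooth solutions. We only use their integrated consequences on compact time intervals. These extend to $H^1$ solutions by regularization of the data and continuous dependence.

\subsection{Strategy of the proof}
The starting point is the mechanism of \cite{MMR3,MP20}, by which a tail drives the scale of a soliton. In those works the tail is designed for that purpose. Here it is supplied by the other soliton.

\smallskip
\noindent(i) \emph{The slow soliton as a tail.} In Section~\ref{S:2} we show that $u$ stays very close to $R$ up to a time $t_0\approx-\delta^{-1}|\log\delta|$, by the monotonicity method of \cite{MMT,Ma05}. After that time, the fast soliton travels in a region where
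\[
R_2(t,x)\approx2\iota m_0\delta\,e^{\delta(x-x_\delta)} .
\]
This tail has a small $L^2$ norm on $x<x_\delta$, but its integral there is of order one.

\smallskip
\noindent(ii) \emph{Emergence of the blow-up regime.} The formal law of \cite{MMR3,MP20} for a soliton with parameters $(\lambda,\sigma)$ in a tail $f$ reads
\[
\frac{d\lambda^{1/2}}{d\sigma}=\frac{f(\sigma)}{2m_0},\qquad\frac{d\sigma}{dt}=\frac1{\lambda^2}.
\]
In our case it gives $\lambda^{1/2}=1+\iota e^{\delta(\sigma-x_\delta)}$. For $\iota=-1$, the scale vanishes at $\sigma=x_\delta$. Near that point $\lambda^{1/2}\approx\delta(x_\delta-\sigma)$, so that $\lambda^{5/2}\approx5\delta(T-t)$. This is the rate found in \cite{MP24}, and we use the odd profile introduced there.

\smallskip
\noindent(iii) \emph{Energy estimates.} The solution has to be followed forward in time up to a singularity at a finite point. A tail fixed in advance is then not an accurate ansatz. Indeed, any error in its value at the blow-up point acts at the same order in $\lambda$ as the tail itself.

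We therefore measure the tail on the solution, in a window placed ahead of the soliton at a logarithmic distance in soliton units. The window is far enough for a Kato-type estimate to control the solution beyond it. It is also close enough for the remainder to be cut off there at a small cost. The truncated remainder is estimated by a linear version of the mixed energy-virial functional of \cite{MMR1}, with the exponential weight used in \cite{MP20}. As in \cite{PW}, this weight gains one derivative, so that all nonlinear terms can be treated as sources.

\section{Persistence of the two solitons before the collision}\label{S:2}

\subsection{Linearized operator}
We use the following known facts.

\begin{lemma}\label{le:L}
\begin{itemize}
\item[(i)] $\cL Q'=0$, $\cL\Lambda Q=-2Q$, $(Q,\Lambda Q)=0$ and $(Q',y\Lambda Q)=\|\Lambda Q\|_{L^2}^2$.
\item[(ii)] There exists $\mu_0>0$ such that, for all $g\in H^1$,
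\begin{align}
(\cL g,g)&\ge\mu_0\|g\|_{H^1}^2-\mu_0^{-1}\Pi(g)^2,\label{coerL}\\
\int\big[3(g')^2+g^2-5Q^4g^2+20yQ^3Q'g^2\big]&\ge\mu_0\|g\|_{H^1}^2-\mu_0^{-1}\Pi(g)^2 .\label{coerV}
\end{align}
\item[(iii)] There exist an odd function $A$ and an even function $Z$, with $A',Z'\in\cY$, such that
\[
(\cL A)'=\Lambda Q,\quad A(\pm\infty)=\mp m_0,\quad (A,y\Lambda Q)=0,\qquad \cL Z=1,\quad Z(\pm\infty)=1 .
\]
\end{itemize}
\end{lemma}

For (i) and \eqref{coerL}, see \cite[Lemma 2.1]{MMR1}. The virial inequality \eqref{coerV} comes from \cite[Proposition 4]{MM00}; see also \cite[Lemma 3.4]{MMR1}. In the notation of \cite[Lemma 2.2]{MP24}, the function $Z$ is $1+R$, and $A$ is $A_1$ plus a suitable multiple of $Q'$.

We need two identities:
\begin{equation}\label{AZ}
(Z,Q)=m_0,\qquad 20\,(Q^3Q',AZ)+(Z,\Lambda Q)=-2m_0 .
\end{equation}
The first is $(Z,Q)=-\frac12(Z,\cL\Lambda Q)=-\frac12\int\Lambda Q$. For the second, write $(\cL A)'=\Lambda Q$ as $20Q^3Q'A=\cL A'-\Lambda Q$, take the scalar product with $Z$, and use $(\cL A',Z)=\int A'=-2m_0$.

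Define
\[
\zeta_1=\Lambda Q-m_0^{-1}(Z,\Lambda Q)\,Q,\qquad\zeta_2=y\Lambda Q .
\]
Both functions are orthogonal to $A$ and $Z$. Moreover,
\begin{equation}\label{matrix}
(\Lambda Q,\zeta_1)=(Q',\zeta_2)=\|\Lambda Q\|_{L^2}^2,\qquad(\Lambda Q,\zeta_2)=(Q',\zeta_1)=0 .
\end{equation}

\begin{lemma}\label{le:mod}
If $g\in H^1$ and $\|g-Q\|_\loc$ is small enough, there is a unique $(\lambda,\sigma)$ near $(1,0)$ such that $z=\lambda^{1/2}g(\lambda\cdot+\sigma)-Q$ satisfies
\begin{equation}\label{ortho}
(z,\zeta_1)=(z,\zeta_2)=0 .
\end{equation}
The parameters depend smoothly on $g$, and $|\lambda-1|+|\sigma|\lesssim\|g-Q\|_\loc$. If moreover $\|g-Q\|_{H^1}$ is small, then with $\mu=M(g)-M(Q)$ and absolute constants $c,C>0$,
\begin{equation}\label{var}
c\,\|g-Q_{\lambda,\sigma}\|_{H^1}^2\le2\lambda^2E(g)+\mu+C\mu^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first part is the implicit function theorem, with the Jacobian \eqref{matrix}. For the second, expand
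\[
2\lambda^2E(g)+\mu=(\cL z,z)+O(\|z\|_{H^1}^3),\qquad2(z,Q)=\mu-\|z\|_{L^2}^2 .
\]
By \eqref{ortho}, $\Pi(z)\lesssim|(z,Q)|$, and \eqref{var} follows from \eqref{coerL}.
\end{proof}

\subsection{Kato identities}
Let $u$ and $f$ be two solutions of \eqref{gkdv}. Set $v=u-f$ and
\[
\cP=\tfrac16\big(u^6-f^6-6f^5v\big),\qquad p=u^5-f^5,\qquad q=u^5-f^5-5f^4v .
\]
Then $v_t+(v_{xx}+p)_x=0$, and $p$, $q$ are the derivatives of $\cP$ with respect to $v$ and $f$. For a smooth bounded weight $\phi(t,x)$, integration by parts as in \cite{Kato} gives
\begin{align}
\frac d{dt}\int\phi v^2&=\int\Big[-3\phi_xv_x^2+(\phi_t+\phi_{xxx})v^2+2\phi_x(vp-\cP)-2\phi f_xq\Big],\label{K1}\\
\frac d{dt}\int\phi\,(v_x^2-2\cP)&=\int\Big[-\phi_x\big((v_{xx}+p)^2+2v_{xx}^2\big)+(\phi_t+\phi_{xxx})v_x^2\nonumber\\
&\qquad\quad-2\phi_t\cP+2\phi_xv_xp_x-2\phi f_tq\Big].\label{K2}
\end{align}

\subsection{Uniform estimates before the collision}

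\begin{proposition}\label{pr:before}
There exist absolute constants $K\ge50$ and $c,C>0$ with the following property. Let $\delta$ be small and
\[
t_0=-K\delta^{-1}|\log\delta| .
\]
Let $u$ be a solution of \eqref{gkdv} such that either \textnormal{(a)} \eqref{pure} holds, or \textnormal{(b)} $u(t_1)=R(t_1)$ for some $t_1\le t_0$. Then $u$ exists up to time $t_0$, and for $t\le t_0$ (with $t\ge t_1$ in case \textnormal{(b)}),
\begin{equation}\label{before}
\|u(t)-R(t)\|_{H^1}\le C\delta^{-C}e^{c\delta t}\le\tfrac12\delta^{10}.
\end{equation}
\end{proposition}

\begin{proof}
Let $L=K_1/\delta$, where $K_1\ge1$ is an absolute constant chosen in Step 2, and put $\omega(t)=e^{t/(10L)}$. We write $X\preceq Y$ if $X\le C\delta^{-C}Y$ with $C$ independent of $K$.

Consider a time interval, starting at $-\infty$ or at $t_1$ and ending no later than $t_0$, on which $\|u-R\|_{H^1}\le\delta^{10}$. We prove that $\|u-R\|_{H^1}\preceq\omega^{1/2}$ on this interval. Since $\omega(t_0)=\delta^{K/(10K_1)}$, the proposition then follows by continuity for $K$ large. We may assume $\omega\le\delta^{10}$.

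\smallskip
\noindent\emph{Step 1: monotonicity.} Let $\phi=\Phi((x-\frac t2)/L)$ and
\[
M_+=\int\phi u^2,\qquad E_+=\int\phi\big(\tfrac12u_x^2-\tfrac16u^6\big),\qquad\mu=M_+-M(Q).
\]
For $|x-\frac t2|\le\frac{|t|}4$ we have $|u|\lesssim\delta^{10}$. Elsewhere, $\phi(1-\phi)\le\omega$. Since $\phi_t=-\frac12\phi_x$ and $|\phi_{xxx}|\le\frac14\phi_x$, the identities \eqref{K1}--\eqref{K2} with $f=0$ give
\[
M_+'\le-\frac15\int\phi_xu^2+C\omega,\qquad E_+'\le C\delta^{40}\int\phi_xu^2+C\omega .
\]
The quantities $\mu$, $E_+$, $M(u)-2M(Q)$ and $E(u)$ tend to $0$ as $t\to-\infty$ in case (a). In case (b) they are $O(\omega(t_1))$ at time $t_1$. By integration,
\begin{equation}\label{mono}
\mu\le CL\omega,\qquad E_++\delta^3\mu\le CL\omega,\qquad|M(u)-2M(Q)|+|E(u)|\lesssim\omega .
\end{equation}

\smallskip
\noindent\emph{Step 2: closeness to two solitons.} Put $u_+=\sqrt\phi\,u$, $u_-=\sqrt{1-\phi}\,u$ and $E_-=E(u)-E_+$. The properties of $\Phi$ and the bound on $u$ from Step 1 give
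\begin{equation}\label{ims}
|E(u_\pm)-E_\pm|\lesssim L^{-2}\int\phi(1-\phi)u^2+\omega .
\end{equation}
Multiplication by $\sqrt\phi$ preserves $R_2$ and removes $R_1$, up to errors $O(\omega)$ in $H^1$. Multiplication by $\sqrt{1-\phi}$ does the opposite. Hence $u_-(t,\cdot+t)$ and
\[
g=\iota\,\delta^{-\frac12}u_+(t,\delta^{-1}\cdot+\delta^2t)
\]
are $O(\delta^9)$-close to $Q$ in $H^1$. Let $d_-$ and $d_+$ be their distances to the modulated ground states given by Lemma~\ref{le:mod}.

We have $M(g)=M_+$, $E(g)=\delta^{-2}E(u_+)$ and
\[
\int\phi(1-\phi)u^2=\int(1-\phi)u_+^2\lesssim d_+^2+\omega .
\]
By \eqref{mono} and \eqref{ims},
\[
E(g)\le-\delta\mu+CK_1^{-2}d_+^2+C\delta^{-2}L\omega .
\]
Insert this in \eqref{var} and fix $K_1$ large. We find
\[
\tfrac c2\,d_+^2\le(1-2\lambda^2\delta+C\mu)\,\mu+C\delta^{-2}L\omega ,
\]
where the factor in parentheses lies in $[\frac12,2]$. Since $\mu\le CL\omega$, it follows that $d_+^2+|\mu|\preceq\omega$. Using \eqref{var} once more, $-E(g)\preceq\omega$.

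Now \eqref{mono} and \eqref{ims} give $|M(u_-)-M(Q)|\preceq\omega$ and $E(u_-)\preceq\omega$. So $d_-^2\preceq\omega$ by \eqref{var}. Since $u=\sqrt\phi\,u_++\sqrt{1-\phi}\,u_-$, we have obtained parameters $\lambda_j(t)$, $\sigma_j(t)$ such that
\begin{equation}\label{two}
\|u(t)-Q_{\lambda_1,\sigma_1}-\iota Q_{\lambda_2,\sigma_2}\|_{H^1}\preceq\omega^{\frac12}.
\end{equation}
In the units of each soliton, they differ from the parameters of $R_j(t)$ by at most $C\delta^{-1}(\|u-R\|_{H^1}+\omega)$.

\smallskip
\noindent\emph{Step 3: the parameters.} Fix $t$ and let $0\le\tau\le1$, with $t+\tau$ in the interval. Let $S(\tau)$ be the sum of the two exact solitons issued from those in \eqref{two}. It is bounded in $W^{1,\infty}$, and it solves \eqref{gkdv} up to an error $O(\omega)$ in $L^2$. The computation \eqref{K1} with $\phi=1$ and Gronwall's lemma give $\|u(t+\tau)-S(\tau)\|_{L^2}\preceq\omega^{1/2}(t)$.

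Compare this with \eqref{two} at time $t+\tau$, separately on $x<\frac t2$ and on $x>\frac t2$. Since $(\lambda,\sigma)\mapsto Q_{\lambda,\sigma}\in L^2$ is locally bi-Lipschitz,
\[
|\lambda_j(t+\tau)-\lambda_j(t)|+|\sigma_j(t+\tau)-\sigma_j(t)-\tau\lambda_j^{-2}(t)|\preceq\omega^{\frac12}(t).
\]
Sum these inequalities from $-\infty$ or from $t_1$, first for $\lambda_j$ and then for $\sigma_j$. Each summation costs a factor $O(L)$. Thus the parameters differ from those of $R_j(t)$ by a quantity $\preceq\omega^{1/2}$, and \eqref{two} gives the claim.
\end{proof}

\begin{remark}\label{rk:exist}
In case (b), the bound \eqref{before} is uniform in $t_1$. Letting $t_1\to-\infty$ and using the compactness argument of \cite{Ma05}, one obtains a solution satisfying \eqref{pure}, for either sign $\iota$.
\end{remark}

\section{Decomposition around the fast soliton}\label{S:3}

From now on, $u$ is any solution of \eqref{gkdv} such that
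\begin{equation}\label{data}
\|u(t_0)-R(t_0)\|_{H^1}\le\delta^{10},
\end{equation}
and $T\le\infty$ is its maximal time of existence. Note that $|M(u)-2M(Q)|+|E(u)|\lesssim\delta^{10}$. We set $f=R_2$ and $v=u-f$.

Fix $\bar\theta\ge2$, with $\bar\theta=2$ if $\iota=-1$. Unless stated otherwise, constants may depend on $\bar\theta$ and $B$, and $\delta$ is small in terms of them.

\subsection{The tail}
We have $Q(x)=12^{1/4}e^{-|x|}(1+e^{-4|x|})^{-1/2}$. Therefore, for $|t|\le\delta^{-3/2}$ and $x\le x_\delta+\delta^{-1}(1+\log\bar\theta)$,
\begin{equation}\label{tail}
f(t,x)=2\iota m_0\delta\,e^{\delta(x-x_\delta)}\big(1+O(\delta^{\frac32})\big),\qquad|\partial_x^jf|\lesssim\delta^{j+1}e^{\delta(x-x_\delta)} .
\end{equation}
On the whole line, $|\partial_x^jf|\lesssim\delta^{j+1/2}$ and $f_t=-\delta^2f_x$.

\subsection{Refined profile}
By Lemma~\ref{le:mod}, for $t\ge t_0$ close to $t_0$ there are $\mathcal C^1$ functions $\lambda$, $\sigma$ such that
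\[
w(s,y)=\lambda^{\frac12}u(t,\lambda y+\sigma)=Q(y)+z(s,y),\qquad s=\int_{t_0}^t\frac{dt'}{\lambda^3},
\]
with $z$ satisfying \eqref{ortho}. This decomposition continues as long as $\|z\|_\loc$ stays small. Let $F$ and $V$ be the functions $f$ and $v$ rescaled in the same way, so that $w=F+V$. With $m_2=\frac{\sigma_s}\lambda-1$, the equation is
\begin{equation}\label{eqw}
w_s+\partial_y(w_{yy}-w+w^5)=\lsl\Lambda w+m_2w_y .
\end{equation}

Define
\begin{equation}\label{defs}
\beta=\delta\lambda^{\frac12},\qquad\theta=e^{\delta(\sigma-x_\delta)},\qquad\ell=\frac B2\log\frac1\beta,\qquad I=(\ell,\ell+1),\qquad x_\ell=\sigma+\lambda\ell .
\end{equation}
Here $\beta$ is the expected size of the interaction and $I$ is the window. Observe that
\begin{equation}\label{ell}
e^{\frac\ell{2B}}=\beta^{-\frac14},\qquad e^{-\frac\ell8}\le\beta^{25},\qquad\ell_s=-\frac B4\lsl .
\end{equation}
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and let $\chi_\ell=\chi(\cdot-\ell)$. The strength of the tail is measured by
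\[
r=-\int w\,\chi_\ell',\qquad a=\frac r{2m_0\beta}.
\]
Thus $r$ is an average of $w$ over $I$. Finally, set
\begin{equation}\label{defeps}
h=\frac{(z,Q)}{m_0},\qquad b=\frac{h-r}{m_0},\qquad\e=z-bA-hZ,\qquad\te=\chi_\ell\,\e .
\end{equation}
The choice of $b$ makes the profile $Q+bA+hZ$ tend to $r$ as $y\to+\infty$. By \eqref{AZ} and \eqref{ortho}, $\e$ is orthogonal to $Q$, $\zeta_1$ and $\zeta_2$. Hence $\Pi(\e)=0$.

Let $m_1=\lsl+b$ and $N=(Q+z)^5-Q^5-5Q^4z$. By Lemma~\ref{le:L}, $\partial_y\cL z=b\Lambda Q+\partial_y\cL\e$. So \eqref{eqw} becomes
\begin{equation}\label{eqz}
z_s=\partial_y\cL\e+m_1\Lambda Q+m_2Q'-N_y+\lsl\Lambda z+m_2z_y .
\end{equation}

\subsection{Bootstrap estimates}
We work on an interval $[t_0,t^\star]\subset[t_0,T)$ on which the decomposition is defined and
\begin{gather}
t\le\delta^{-\frac32},\qquad\theta\le\bar\theta,\qquad\lambda\le(2+\bar\theta)^2,\label{BS1}\\
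|h|\le\beta^{\frac54},\qquad\|\te\|_{H^1_B}\le\beta^{\frac32},\qquad\|v\|_{H^1(x>x_\ell)}\le\delta^5 .\label{BS2}
\end{gather}
In particular $\beta\lesssim\delta$. At time $t_0$, \eqref{data}, \eqref{tail} and $K\ge50$ give
\begin{equation}\label{init}
|\lambda-1|+|\sigma-t_0|+\theta+|h|+|b|+\|v\|_{H^1(x>x_\ell)}\lesssim\delta^{10},\qquad\|\te\|_{H^1_B}\lesssim\delta^9 .
\end{equation}
So \eqref{BS1}--\eqref{BS2} hold strictly at $t_0$.

\begin{lemma}\label{le:size}
Under \eqref{BS1}--\eqref{BS2}, the following estimates hold:
\begin{gather}
a=\iota\theta+O(\delta^{\frac12}),\qquad|r|+|b|\lesssim\beta,\label{e:a}\\
\|w_y\|_{L^2(I)}+\|\e\|_{H^1(I)}\lesssim\beta^2,\qquad\|\e_{yy}\|_{L^2(I)}\lesssim\beta^2+\|V_{yy}\|_{L^2(I)},\label{e:I}\\
\|\e\|_{H^1_B(y<\ell+1)}\lesssim\beta^{\frac32},\qquad\|\e\|_\loc\le\|\te\|_{L^2_B}+C\beta^2,\qquad\Pi(\te)\lesssim\beta^2,\label{e:loc}\\
\|z\|_{L^2(y<\ell)}^2\lesssim\delta,\qquad\|z_y\|_{L^2}^2\lesssim\beta,\qquad\|z\|_{L^\infty}\lesssim\beta^{\frac14}.\label{e:glob}
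\end{gather}
\end{lemma}

\begin{proof}
Since $\lambda(\ell+1)\lesssim|\log\delta|$, the expansion \eqref{tail} applies for $y\le\ell+1$. On $I$ it gives $f=2\iota m_0\delta\theta+O(\delta^{3/2})$, while $|v|\lesssim\delta^5$. This proves \eqref{e:a}.

On $I$ we have $|F_y|+|F_{yy}|\lesssim\beta^2$, and $\|V_y\|_{L^2(I)}\le\lambda\delta^5\le\beta^2$. The function $w-r$ has zero average on $I$ for the weight $-\chi_\ell'$. Hence $\|w-r\|_{H^1(I)}\lesssim\|w_y\|_{L^2(I)}\lesssim\beta^2$. Moreover, $Q+bA+hZ-r$ and its derivatives are $O(e^{-\ell/2})$ on $I$. This proves \eqref{e:I}.

The first bound in \eqref{e:loc} follows from \eqref{BS2}, \eqref{e:I} and \eqref{ell}. The other two follow from $\Pi(\e)=0$, because $\|z\|_{L^2}\lesssim1$ and so the region $y>\ell$ contributes $O(e^{-\ell/4})$.

By \eqref{tail}, $\int_{x<x_\ell}f^2\lesssim\delta$. With \eqref{BS2}, this gives $\int_{y>\ell}w^2=M(Q)+O(\delta)$. Conservation of mass then yields $\int_{y<\ell}(Q+z)^2=M(Q)+O(\delta)$. Since $(z,Q)=m_0h$, the first bound in \eqref{e:glob} follows.

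Conservation of energy reads
\[
\lambda^2E(u)=-m_0h+\frac12\int z_y^2-\frac16\int\big[(Q+z)^6-Q^6-6Q^5z\big].
\]
The last integrand is $O(Q^4z^2+z^6)$, and $\int Q^4z^2\lesssim\beta^2$ by \eqref{e:loc}. The Gagliardo--Nirenberg inequality on a half-line gives $\int_{y<\ell}z^6\lesssim\delta^2\|z_y\|_{L^2}^2$. On the other side,
\[
\int_{y>\ell}z^6\lesssim\lambda^2\int_{x>x_\ell}u^6+e^{-\ell}\lesssim\beta^2 .
\]
Therefore $\|z_y\|_{L^2}^2\lesssim\beta$. Finally, $\|z\|_{L^\infty}^2\le\|z\|_{L^2}\|z_y\|_{L^2}$.
\end{proof}

\subsection{Modulation and parameter estimates}

\begin{lemma}\label{le:param}
There is an absolute constant $C_0$, independent of $B$ and $\bar\theta$, such that under \eqref{BS1}--\eqref{BS2},
\begin{gather}
|m_1|+|m_2|\le C_0\|\te\|_{L^2_B}+C\beta^2,\label{e:m}\\
|h_s+2bh|\lesssim\beta^{\frac52},\qquad\Big|r_s-\frac12\lsl r\Big|\lesssim\|w_y\|_{L^2(I)} .\label{e:h}
\end{gather}
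Consequently,
\begin{gather}
\lsl=2\beta\big(a+O(\beta^{\frac14})\big),\qquad\sigma_s=\lambda\big(1+O(\beta^{\frac32})\big),\qquad|b_s|+|h_s|\lesssim\beta^2,\label{e:law}\\
t-t_0\lesssim\sigma(t)-\sigma(t_0)\lesssim\delta^{-1}|\log\delta| .\label{e:time}
\end{gather}
\end{lemma}

\begin{proof}
Project \eqref{eqz} on $\zeta_j$. By \eqref{ortho} and \eqref{matrix},
\[
\|\Lambda Q\|_{L^2}^2\,m_j=(\e,\cL\zeta_j')-(N,\zeta_j')+(m_1-b)(z,\Lambda\zeta_j)+m_2(z,\zeta_j') .
\]
Since $|N|\lesssim z^2$ and $\|z\|_\loc\lesssim\beta$, estimate \eqref{e:m} follows from \eqref{e:loc}.

Next, project \eqref{eqz} on $Q$. Using $\cL Q'=0$ and $(z,\Lambda Q)=h(Z,\Lambda Q)$,
\[
m_0h_s=(N,Q')+(b-m_1)\,h\,(Z,\Lambda Q)-m_2(z,Q') .
\]
We have $N=10Q^3z^2+O(|z|^3)$. By parity, $(Q^3Q',A^2)=(Q^3Q',Z^2)=0$. Hence
\[
(N,Q')=20\,bh\,(Q^3Q',AZ)+O(\beta^{\frac52}).
\]
The first estimate in \eqref{e:h} now follows from \eqref{AZ} and \eqref{e:m}.

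Let $\varrho=-\chi_\ell'$. By \eqref{eqw},
\[
r_s-\frac12\lsl r=\int w_y\Big[-\varrho''+\Big(1-5w^4+\lsl\,y+m_2+\ell_s\Big)\varrho\Big].
\]
The bracket is bounded and supported in $\bar I$, because $|\lsl|\,\ell\lesssim\beta\ell\lesssim1$. This proves the second estimate in \eqref{e:h}.

Finally, \eqref{e:law} follows from $\lsl=(r-h)/m_0+m_1$ and the previous bounds. Since $dt=\lambda^2(1+m_2)^{-1}d\sigma$, we deduce \eqref{e:time} from \eqref{BS1}.
\end{proof}

\section{Energy estimates}\label{S:4}

\subsection{Persistence of the tail ahead of the soliton}
We first show that, beyond the window, $u$ remains close to $f$ in the original variables, uniformly as $\lambda\to0$.

\begin{proposition}\label{pr:right}
Under \eqref{BS1}--\eqref{BS2},
\begin{equation}\label{right}
\|v(t)\|_{H^1(x>x_\ell)}^2+\int_0^{s(t)}\lambda^{-2}\Big(\|V_y\|_{L^2(I)}^2+\|V_{yy}\|_{L^2(I)}^2\Big)ds\lesssim\delta^{20}.
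\end{equation}
\end{proposition}

\begin{proof}
With $y=(x-\sigma)/\lambda$, set
\[
\phi(t,x)=\Phi(y-\ell),\qquad\cJ=\int\phi\,(v^2+v_x^2-2\cP)\,dx .
\]
Writing $\Phi'$ for $\Phi'(y-\ell)$, we have
\[
\phi_x=\lambda^{-1}\Phi',\qquad|\phi_{xxx}|\le\tfrac14\lambda^{-3}\Phi',\qquad\phi_t=-\lambda^{-3}\Big(1+m_2+\ell_s+\lsl\,y\Big)\Phi' .
\]
We add \eqref{K1} and \eqref{K2} and treat the terms by regions.

\smallskip
\noindent\emph{The region $y\ge\ell/2$.} Here $|v|+|f|\lesssim\delta^{1/2}$. For $y\ge\ell$ this follows from \eqref{BS2}. For $\ell/2\le y\le\ell$, \eqref{e:a} and \eqref{e:loc} give $|w|\lesssim\beta$, that is, $|u|\lesssim\delta$. Hence, in this region,
\[
|\cP|+|vp|\lesssim\delta^2v^2,\qquad|p_x|\lesssim\delta^2(|v|+|v_x|),\qquad(|f_x|+|f_t|)\,|q|\lesssim\delta^3v^2 .
\]
In $\Omega=\{\ell/2\le y\le\beta^{-1/2}\}$, we also have $\phi_t+\phi_{xxx}\le-\frac12\lambda^{-3}\Phi'$ and $|\phi_t|\lesssim\lambda^{-3}\Phi'$. Since $\lambda\lesssim1$, the terms containing $\cP$ or $p$ without a sign are absorbed in $\Omega$ by $-\frac12\lambda^{-3}\Phi'(v^2+v_x^2)$. The terms containing $q$ contribute $O(\delta^3\int\phi v^2)$ on $y\ge\ell/2$.

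\smallskip
\noindent\emph{The remaining terms.} Outside $\Omega$ we have $(1+|y|)\Phi'\lesssim\beta^{40}$, and for $y<\ell/2$ we have $\phi\lesssim\beta^{40}$. By \eqref{e:glob}, $\|V\|_{H^1}+\|F\|_{H^1}\lesssim1$. The terms containing $v_{xx}$ are nonpositive. After rescaling, each of the other remaining terms is $O(\lambda^{-5}\beta^{40})=O(\delta^{40})$.

\smallskip
Since $\Phi'\gtrsim1$ on $I$, we obtain
\[
\frac{d\cJ}{dt}+c\int_{y\in I}\big(\lambda^{-3}v_x^2+\lambda^{-1}v_{xx}^2\big)\,dx\lesssim\delta^3\int\phi v^2+\delta^{40}.
\]
The same splitting gives $\cJ\ge\frac12\int\phi(v^2+v_x^2)-C\delta^{40}$. By \eqref{data}, $\cJ(t_0)\lesssim\delta^{20}$. We conclude by Gronwall's lemma, using \eqref{e:time} and $dt=\lambda^3ds$.
\end{proof}

\subsection{The energy-virial functional}
The next result is linear. It fixes the constant $B$.

\begin{proposition}\label{pr:lin}
There exist $B\ge400$, constants $c,C>0$ and a quadratic form $\cG$ on $H^1_B$ with the following properties.
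\begin{enumerate}
\item Coercivity:
\begin{equation}\label{coerG}
c\|g\|_{H^1_B}^2-C\,\Pi(g)^2\le\cG(g),\qquad|\cG(g)|\le C\|g\|_{H^1_B}^2 .
\end{equation}
\item Time derivative: if $g$ is smooth, with derivatives in $L^2_B$, and
\[
g_s=\partial_y\cL g+m_1\Lambda Q+m_2Q'+G,\qquad|m_1|+|m_2|\le C_0\|g\|_{L^2_B}+n,
\]
then
\begin{equation}\label{dG}
\frac d{ds}\cG(g)+c\|g\|_{H^2_B}^2\le C\big(\|G\|_{L^2_B}^2+\Pi(g)^2+n^2\big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, constants are independent of $B$ unless they are written $C_B$. Let $\Psi$ be smooth and nondecreasing, with $\Psi(y)=e^y$ for $y\le-1$, $\Psi=1$ for $y\ge-\frac12$, and $\Psi(y)\ge e^y$ for $y\le0$. Set
\[
\varphi=e^{\frac yB},\qquad\psi=\Psi\Big(\frac yB\Big),\qquad U=5Q^4,\qquad\cF(g)=\int\psi\,(g_y^2-Ug^2)+\int\varphi g^2 .
\]

\noindent\emph{Coercivity of $\cF$.} The weight $\varphi_0=e^{-|y|/B}$ satisfies $\varphi_0\le\min(\varphi,\psi)$ and $\psi-\varphi_0\le|y|/B$. With $\hat g=\varphi_0^{1/2}g$,
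\[
\cF(g)\ge(\cL\hat g,\hat g)-\frac CB\|\hat g\|_{H^1}^2+\int(\varphi-\varphi_0)g^2,\qquad\Pi(\hat g)\le\Pi(g)+\frac CB\|\hat g\|_{L^2}.
\]
By \eqref{coerL}, for $B$ large,
\begin{equation}\label{coerF}
\cF(g)\ge c\|g\|_{L^2_B}^2-C\,\Pi(g)^2 .
\end{equation}

\noindent\emph{Contribution of $\partial_y\cL g$.} If $g_s=\partial_y\cL g$, integration by parts gives
\begin{align*}
\frac d{ds}\int\varphi g^2&=-3\int\varphi'g_y^2-\int(\varphi'-\varphi''')g^2+\int(U\varphi'-U'\varphi)g^2,\\
\frac d{ds}\int\psi(g_y^2-Ug^2)&=-\int\psi'\big[(g_{yy}+Ug)^2+2g_{yy}^2+g_y^2\big]+\int\psi'''g_y^2\\
&\quad+\int(\psi U)'g^2+2\int\psi'g_y(Ug)_y .
\end{align*}
We use the bounds
\[
|\varphi'''|+|\psi'''|+\psi'(U+|U'|)\lesssim B^{-2}\varphi,\qquad\Big|\varphi-\psi-\frac yB\varphi\Big|\lesssim B^{-2}y^2e^{\frac{|y|}B}.
\]
They show that the sum of the two right-hand sides is at most
\[
-\frac1B\int\varphi\,\big[3g_y^2+g^2-Ug^2+yU'g^2\big]+\frac C{B^2}\|g\|_{H^1_B}^2 .
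\]
Apply \eqref{coerV} to $\varphi^{1/2}g$, noting that $\Pi(\varphi^{1/2}g)\le\Pi(g)+CB^{-1}\|g\|_{L^2_B}$. For $B$ large, the last display is at most $-\frac{\mu_0}{3B}\|g\|_{H^1_B}^2+C\,\Pi(g)^2$.

\smallskip
\noindent\emph{Contribution of the modulation terms.} For $k\in\{\Lambda Q,Q'\}$, the differential of $\cF$ at $g$ in the direction $k$ is
\[
2\int\psi(g_yk'-Ugk)+2\int\varphi gk=2(g,\cL k)+\frac2B(g,yk)+O\big(B^{-2}\|g\|_{H^1_B}\big).
\]
The functions $\cL k$ and $yk$ belong to the span of $Q$, $\Lambda Q$ and $y\Lambda Q$. So the modulation terms contribute at most
\[
C\big(C_0\|g\|_{L^2_B}+n\big)\big(\Pi(g)+B^{-2}\|g\|_{H^1_B}\big).
\]

\noindent\emph{Conclusion.} The source $G$ contributes at most $C\|g\|_{H^2_B}\|G\|_{L^2_B}$. We now fix $B$ large, depending only on $\mu_0$ and $C_0$. Then
\begin{equation}\label{dF}
\frac d{ds}\cF(g)+\frac{\mu_0}{4B}\|g\|_{H^1_B}^2\le C\|g\|_{H^2_B}\|G\|_{L^2_B}+C_B\big(\Pi(g)^2+n^2\big).
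\end{equation}
To control $g_{yy}$, write $g_s=-g_{yyy}+g_y+G_1$, where $\|G_1\|_{L^2_B}\le C_B(\|g\|_{H^1_B}+n+\|G\|_{L^2_B})$. Then
\begin{align*}
\frac d{ds}\int\varphi g_y^2&=-\frac3B\int\varphi g_{yy}^2-\Big(\frac1B-\frac1{B^3}\Big)\int\varphi g_y^2-2\int(\varphi g_y)_yG_1\\
&\le-\frac2B\int\varphi g_{yy}^2+C_B\big(\|g\|_{H^1_B}^2+n^2+\|G\|_{L^2_B}^2\big).
\end{align*}
Take $\cG=\cF+\kappa\int\varphi g_y^2$, with $\kappa>0$ small depending on $B$. Then \eqref{coerG} follows from \eqref{coerF}, and \eqref{dG} follows from \eqref{dF} and Young's inequality.
\end{proof}

\subsection{Control of the truncated remainder}

\begin{proposition}\label{pr:eps}
Under \eqref{BS1}--\eqref{BS2}, we have $\|\te\|_{H^1_B}\lesssim\beta^{7/4}$.
\end{proposition}

\begin{proof}
By \eqref{defeps} and \eqref{eqz},
\[
\te_s=\partial_y\cL\te+m_1\Lambda Q+m_2Q'+\chi_\ell G_1+G_2+G_3,
\]
where
\begin{gather*}
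G_1=-b_sA-h_sZ-N_y+\lsl\Lambda z+m_2z_y,\\
G_2=(\chi_\ell-1)(m_1\Lambda Q+m_2Q'),\qquad G_3=[\chi_\ell,\partial_y\cL]\e-\ell_s\chi_\ell'\e .
\end{gather*}

\noindent\emph{Estimate of $G_1$.} We have $|N_y|\lesssim|z||z_y|+Qz^2$. The functions $A$, $Z$, $\Lambda A$, $\Lambda Z$ are bounded. By Lemmas~\ref{le:size} and \ref{le:param},
\[
|G_1|\lesssim\beta^2+\beta^{\frac14}(|\e|+|\e_y|)+\beta|y||\e_y| .
\]
By \eqref{ell}, $\|\chi_\ell\|_{L^2_B}\lesssim\beta^{-1/4}$. Together with \eqref{e:loc}, this shows that the first two terms contribute $O(\beta^{7/4})$ to $\|\chi_\ell G_1\|_{L^2_B}$.

For the third term, note that $\ell+1\le\beta^{-1/4}$. The region $-\beta^{-1/4}<y<\ell+1$ contributes $O(\beta^{3/4}\beta^{3/2})$. The region $y<-\beta^{-1/4}$ contributes $O(\beta^2)$, because of the exponential weight and $\|\e_y\|_{L^2}\lesssim1$. Thus $\|\chi_\ell G_1\|_{L^2_B}\lesssim\beta^{7/4}$.

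\smallskip
\noindent\emph{Estimates of $G_2$ and $G_3$.} We have $\|G_2\|_{L^2_B}\lesssim e^{-\ell/2}\le\beta^2$. The term $G_3$ is supported in $\bar I$ and involves at most two derivatives of $\e$. By \eqref{e:I} and $\beta^4=\delta^4\lambda^2$,
\[
\|G_3\|_{L^2_B}^2\lesssim\beta^{-\frac12}\big(\beta^4+\|V_{yy}\|_{L^2(I)}^2\big)=\beta^{\frac72}(1+D),\qquad D=\delta^{-4}\lambda^{-2}\|V_{yy}\|_{L^2(I)}^2 .
\]
Proposition~\ref{pr:right} gives $\int D\,ds\le1$.

\smallskip
\noindent\emph{Conclusion.} By \eqref{e:m} and \eqref{e:loc}, Proposition~\ref{pr:lin} applies to $\te$ with $n+\Pi(\te)\lesssim\beta^2$. Since $|\beta_s|\lesssim\beta^2$, the function $X=\beta^{-7/2}\cG(\te)$ satisfies
\[
X_s+cX\le C(1+D)
\]
for some $c>0$. By \eqref{init}, $X\le1$ at $s=0$. Hence $X\le C$, and \eqref{coerG} gives the result.
\end{proof}

\section{Blowup and flattening}\label{S:5}

\subsection{End of the bootstrap argument}

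\begin{proposition}\label{pr:close}
Under \eqref{BS1}--\eqref{BS2},
\begin{equation}\label{lam}
\big|\lambda^{\frac12}-1-\iota\theta\big|\lesssim\delta^{\frac14}|\log\delta|,\qquad|h|\lesssim|\log\delta|\,\beta^{\frac32}.
\end{equation}
If $\iota=-1$, the estimates \eqref{BS1}--\eqref{BS2} hold on $[t_0,T)$. If $\iota=1$, they hold up to a time $t<T$ at which $\theta=\bar\theta$.
\end{proposition}

\begin{proof}
By \eqref{e:law}, $\sigma$ is increasing, and we use it as a variable. From \eqref{e:law} and \eqref{e:a},
\begin{equation}\label{ode}
\frac{d\lambda^{1/2}}{d\sigma}=\delta\big(a+O(\beta^{\frac14})\big)=\iota\,\frac{d\theta}{d\sigma}+O(\delta^{\frac54}).
\end{equation}
The first estimate in \eqref{lam} follows by integration, using \eqref{init} and \eqref{e:time}.

Next, \eqref{e:m} and \eqref{e:h} give
\[
\Big|\Big(\frac h{\lambda^2}\Big)_s\Big|=\frac{|h_s+2bh-2m_1h|}{\lambda^2}\lesssim\frac{\beta^{5/2}}{\lambda^2},\qquad\text{so that}\qquad\Big|\frac d{d\sigma}\frac h{\lambda^2}\Big|\lesssim\delta^{\frac52}\lambda^{-\frac74}.
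\]
As long as $\iota\theta\ge-\frac12$, we have $\lambda\gtrsim1$, and so $\int\lambda^{-7/4}d\sigma\lesssim\delta^{-1}|\log\delta|$. If $\iota\theta$ reaches $-\frac12$, then $d\lambda^{1/2}/d\sigma\le-\delta/4$ from then on, by \eqref{ode}. This second phase contributes $O(\delta^{-1}\lambda^{-5/4})$ to the integral, where $\lambda$ is the current value. Therefore
\[
|h|\lesssim\delta^{\frac32}\lambda^2\big(|\log\delta|+\lambda^{-\frac54}\big)\lesssim|\log\delta|\,\beta^{\frac32}.
\]

For $\delta$ small, \eqref{lam}, \eqref{e:time} and Propositions~\ref{pr:right} and \ref{pr:eps} strictly improve every inequality in \eqref{BS1}--\eqref{BS2}, except possibly $\theta\le\bar\theta$. The decomposition can be continued as long as $t<T$. Indeed $\|z\|_\loc\lesssim\beta$, and by \eqref{e:glob},
\begin{equation}\label{grad}
\lambda\|\partial_xu\|_{L^2}=\|Q'\|_{L^2}+O(\beta^{\frac12}),
\end{equation}
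so $\lambda$ cannot tend to $0$ before time $T$.

If $\iota=-1$, then \eqref{lam} gives $\theta\le\frac32<\bar\theta$, and the estimates hold on $[t_0,T)$. If $\iota=1$, then $\lambda\ge\frac12$, so $u$ is bounded in $H^1$ as long as $\theta\le\bar\theta$. By \eqref{e:time}, this lasts only a finite time. Hence $\theta$ reaches $\bar\theta$ before $T$.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{th:3}
The conclusions of Theorems~\ref{th:1} and \ref{th:2} hold for every $H^1$ solution of \eqref{gkdv} which satisfies \eqref{data}. If $\iota=-1$, the decomposition \eqref{dec} holds on $[t_0,T)$, and
\begin{equation}\label{intact}
\sup_{t_0\le t<T}\|u(t)-R_2(t)\|_{H^1(x>x_*)}\le\delta^5 .
\end{equation}
\end{theorem}

\begin{proof}
Let $\eta=u-Q_{\lambda,\sigma}-f$. On the interval given by Proposition~\ref{pr:close}, Lemma~\ref{le:size} gives
\begin{gather*}
\|\eta\|_{L^2}\le\|z\|_{L^2(y<\ell)}+\|f\|_{L^2(x<x_\ell)}+\|v\|_{L^2(x>x_\ell)}+\|Q\|_{L^2(y>\ell)}\lesssim\delta^{\frac12},\\
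\lambda\|\partial_x\eta\|_{L^2}\le\|z_y\|_{L^2}+\lambda\|f_x\|_{L^2}\lesssim\beta^{\frac12}.
\end{gather*}
These are the bounds in \eqref{dec}.

\smallskip
\noindent\emph{Equal signs.} Take $\bar\theta=\max(2,\bar\lambda^{1/2})$. By \eqref{lam}, $\lambda>\bar\lambda$ when $\theta=\bar\theta$. So $\lambda(\bar t)=\bar\lambda$ at some earlier time $\bar t$, and $\|\eta(\bar t)\|_{H^1}\lesssim\delta^{1/2}$.

\smallskip
\noindent\emph{Opposite signs: blowup.} By \eqref{e:time}, $T$ is finite. Hence $\|\partial_xu(t)\|_{L^2}\to\infty$, and $\lambda(t)\to0$ by \eqref{grad}. The function $\sigma$ is increasing and bounded, so it has a limit $x_*$. Passing to the limit in \eqref{lam},
\begin{equation}\label{thetastar}
e^{\delta(x_*-x_\delta)}=1+O\big(\delta^{\frac14}|\log\delta|\big).
\end{equation}
This gives the estimate on $x_*$ in \eqref{const}.

\smallskip
\noindent\emph{The blow-up rate.} We show that $a$ converges. By \eqref{e:h} and \eqref{tail},
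\[
|a_s|=\frac1{2m_0\beta}\Big|r_s-\frac12\lsl r\Big|\lesssim\delta\lambda+\delta^{-1}\lambda^{-\frac12}\|V_y\|_{L^2(I)} .
\]
We have $\int\lambda\,ds\lesssim x_*-\sigma(t_0)<\infty$. By the Cauchy--Schwarz inequality and \eqref{right},
\[
\int\lambda^{-\frac12}\|V_y\|_{L^2(I)}\,ds\le\Big(\int\lambda\,ds\Big)^{\frac12}\Big(\int\lambda^{-2}\|V_y\|_{L^2(I)}^2\,ds\Big)^{\frac12}<\infty .
\]
So $a$ has a limit $-a_*$ as $t\uparrow T$. By \eqref{e:a} and \eqref{thetastar}, $a_*=1+O(\delta^{1/5})$. Since $\beta\to0$, \eqref{e:law} and \eqref{ode} give
\[
\frac{d\lambda^{5/2}}{dt}\to-5a_*\delta,\qquad\frac{d\lambda^{1/2}}{d\sigma}\to-a_*\delta\qquad\text{as }t\uparrow T .
\]
This proves \eqref{rate}.

\smallskip
\noindent\emph{The blow-up time.} By \eqref{e:law}, \eqref{e:time} and \eqref{lam},
\[
T-t_0=\int_{\sigma(t_0)}^{x_*}\frac{\lambda^2}{1+m_2}\,d\sigma=\int_{\sigma(t_0)}^{x_*}(1-\theta)^4\,d\sigma+O(\delta^{-\frac45}).
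\]
Using $d\theta=\delta\theta\,d\sigma$, \eqref{init} and \eqref{thetastar}, we find
\[
T=x_*+\frac1\delta\int_0^1\frac{(1-\theta)^4-1}{\theta}\,d\theta+O(\delta^{-\frac45})=x_\delta-\frac{25}{12\,\delta}+O(\delta^{-\frac45}).
\]

Finally, \eqref{ode} gives $x_*-\sigma\gtrsim\lambda^{1/2}/\delta=\lambda/\beta$, which is much larger than $\lambda\ell$. So $x_\ell\le x_*$, and \eqref{intact} follows from \eqref{BS2}.
\end{proof}

\subsection{Proof of Theorems~\ref{th:1} and \ref{th:2}}
Let $u$ satisfy \eqref{pure}. By Proposition~\ref{pr:before}, $u$ exists up to time $t_0$ and satisfies \eqref{data}. Theorem~\ref{th:3} then gives both results. \qed

\smallskip
The bound \eqref{before} places $u(t_0)$ in the interior of the ball \eqref{data}. By continuous dependence, for $\iota=-1$, the same type of blowup therefore occurs for all data close enough in $H^1$ to $u(t)$, for any given $t<T$. The explicit data mentioned in the Introduction correspond, after translation, to case (b) of Proposition~\ref{pr:before}.

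\end{document}
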